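# Quasi-isometric rigidity of nilpotent groups: dimension at most six, and generic presentations

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is conjectured that quasi-isometric simply connected nilpotent Lie groups are isomorphic. We prove this in dimension at most six, which settles the case of the two five-dimensional filiform groups. We also prove it when one of the groups is almost abelian, is a jet group, or has a generic presentation with few relations, of any nilpotency class.

## 1. Introduction

Throughout, $N$ and $H$ are simply connected nilpotent Lie groups with left-invariant Riemannian metrics and Lie algebras $\mathfrak n,\mathfrak h$. We write $\gamma_j$ for the lower central series (of $\mathfrak h$, unless indicated) and $\operatorname{gr}\mathfrak h=\bigoplus V_j$, where $V_j=\gamma_j/\gamma_{j+1}$. Call $H$ **rigid** if every $N$ quasi-isometric to $H$ is isomorphic to $H$. The classification conjecture [FM1, Co] says that every $H$ is rigid.

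### Previous results

- Pansu [P1, P2] proved that $\operatorname{gr}\mathfrak h$ is a quasi-isometry invariant. In particular, groups of class at most two are rigid.
- For groups with lattices, Shalom [Sh] proved invariance of the Betti numbers and Sauer [Sa] that of the real cohomology ring. Gotfredsen and Kyed [GK] removed the lattice assumption. Mukherjee, Samanta and Thandar [MST] showed that the ring isomorphism can be matched with Pansu's in degree one. Amann [Am] used Pansu's and Sauer's theorems to construct rigid examples.
- Dehn functions [LPT, GLP] and distorted central extensions [DLT] separate certain central products from their graded groups.

These results leave the conjecture open in dimension five (see [Co]), for the pair

$$L_{5,7}:\ [e_1,e_i]=e_{i+1}\ (i=2,3,4),\qquad L_{5,6}:\ \text{the same, and }[e_2,e_3]=e_5 .$$

The preprint [Da] announces the full conjecture, through the claim that integrable measure equivalence determines the Malcev completion. That claim contradicts [DLT], where nilpotent groups with the same graded group are shown to be integrably measure equivalent. We do not use it.

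### New results

**Theorem A.** *Every simply connected nilpotent Lie group of dimension at most six is rigid. In particular, the groups $L_{5,6}$ and $L_{5,7}$ are not quasi-isometric.*

Thus finitely generated torsion-free nilpotent groups of Hirsch length at most six are quasi-isometric if and only if their real Malcev completions are isomorphic. The main ingredient holds in all dimensions.

**Theorem B.** *Let $E\ne0$ be an abelian Lie algebra, and let $M=M_0\oplus M_1\oplus M_2$ be an $E$-module with $EM_i\subset M_{i+1}$, where $M_3=0$. Let $\pi:\mathfrak h\to M\rtimes E$ be a surjective homomorphism, and put $\mathfrak k=\pi^{-1}(M)$. Assume:*

- **(B1)** *$vEM_0\neq0$ for every nonzero $v\in E$;*
- **(B2)** *$[\mathfrak k,\gamma_2]\subset\gamma_4$;*
- **(B3)** *$[\mathfrak k,[\mathfrak k,\mathfrak k]]=0$.*

*Then $H$ is rigid.*

The hypotheses hold if $\mathfrak h$ has class at least three and an ideal $\mathfrak k$ with

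$$\operatorname{codim}\mathfrak k=1,\qquad [\mathfrak k,\mathfrak k]\subset\gamma_4,\qquad [\mathfrak k,[\mathfrak k,\mathfrak k]]=0. \tag{1}$$

Indeed, $\mathfrak h/\gamma_4$ is then of the form $\mathbb R^m\rtimes\mathbb R$, and we take $M$ to be a Jordan block of size three. Together with Pansu's theorem, this shows that every nilpotent group $\mathbb R^m\rtimes\mathbb R$ is rigid, including all model filiform groups. Theorem B also covers the jet groups $P_k\rtimes\mathbb R^d$ for $k\ge2$, where $P_k$ is the space of polynomial maps $\mathbb R^d\to\mathbb R^m$ of degree at most $k$. Here one takes $M=P_k/P_{k-3}$.

**Theorem C.** *Assume:*

- **(C1)** *$\dim V_1\geq2$, and every graded automorphism of the two-step algebra $V_1\oplus V_2$ is scalar on $V_1$;*
- **(C2)** *whenever $j\ge2$ and $\gamma_j$ is nonabelian, the map $\operatorname{ad}v:V_1^{\mathbb C}\to V_{j+1}^{\mathbb C}$ has rank at least two for every nonzero $v\in V_j^{\mathbb C}$.*

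*Then $H$ is rigid.*

Condition (C2) is vacuous for metabelian groups, and so for groups of class three.

**Corollary D.** *Let $d\ge10$ be even, let $3\le k\le d/2-1$, and let $\mathfrak f$ be free nilpotent of rank $d$ and any class $s\geq 2$. For $(r_1,\dots,r_k)$ in a nonempty Zariski open subset of $[\mathfrak f,\mathfrak f]^k$, the group with Lie algebra $\mathfrak f/(r_1,\dots,r_k)$ is rigid.*

We do not prove the conjecture in general.

### Method

We construct isomorphisms using the idea of Maruhashi [Ma, §3]. He regards a cocycle with values in a nilpotent group as a Maurer–Cartan form, and makes it constant one layer of the lower central series at a time. At each step he averages against an invariant measure and removes the remainder by a gauge transformation. This uses his hypothesis that real-valued cocycles are cohomologous to constants.

A quasi-isometry also gives a Maurer–Cartan form, but that hypothesis fails, already for $\mathbb R$. We show that it is not needed on an ideal of class at most two (§3). On the remaining layers, we show that the Maurer–Cartan equation of the *deeper* layers forces a substitute for it (§§4 and 6).

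## 2. Tools

### Smoothing

A compactly supported probability measure $\nu$ on $H$ has a unique barycentre $b$, defined by $\int\log(b^{-1}h)\,d\nu(h)=0$. Solving this equation along the lower central series shows that $\log b$ is a polynomial in finitely many moments of $\nu$. The barycentre commutes with left translations.

Given a quasi-isometry $f:N\to H$, which we may take to be Borel, replace $f(p)$ by the barycentre of the image of a fixed smooth bump measure translated to $p$. This moves $f$ a bounded distance. We may therefore assume that $f$ is smooth, and that the pullback $\omega$ of the left Maurer–Cartan form is bounded, as is each of its left-invariant derivatives.

We identify Lie algebra elements with left-invariant vector fields. Then

$$X\omega(Y)-Y\omega(X)+R(\omega)(X,Y)=0, \tag{2}$$

where $R(\phi)(X,Y)=[\phi X,\phi Y]-\phi[X,Y]$. A linear map $\phi$ is a homomorphism exactly when $R(\phi)=0$.

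### The free cover

Choose a basis of a complement of $\gamma_2\mathfrak n$, and call its elements the *generators*. Let $\tilde N$ be the free nilpotent group on them, of the same class $s$ as $N$. We pull functions back from $N$ to $\tilde N$ without comment. Let $|q|$ be the Carnot–Carathéodory norm on $\tilde N$. A *$Z$-line* is a curve $a\mapsto p\exp(aZ)$. We use two standard facts.

- **(F1)** Every $q\in\tilde N$ is a product of boundedly many elements $\exp(aZ)$, with $Z$ a generator and $|a|\le C|q|$.
- **(F2)** For fixed $p,q$, the distance from $p\exp(aZ)$ to $q\exp(aZ)$ is $o(|a|)$. Hence the asymptotic slopes of a uniformly continuous function along two $Z$-lines agree whenever they exist.

Give the generators positive integer degrees, equal to $1$ unless stated otherwise. This grades the enveloping algebra $U$ of $\tilde{\mathfrak n}$ and defines dilations $\delta_\ell$. A *word* is a product of generators in $U$.

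### Blow-downs

We use the following form of Pansu's theorems [P1, P2]. For any points $p_n$ and scales $t_n\to\infty$, the maps $q\mapsto f(p_n)^{-1}f(p_nq)$, rescaled by $t_n$, subconverge to a bi-Lipschitz homeomorphism $\operatorname{gr}N\to\operatorname{gr}H$. Such a *blow-down* is differentiable almost everywhere, and its differentials are graded isomorphisms.

Let $f_1:\tilde N\to V_1$ be the abelianization of $f$. Along the same subsequence, $t_n^{-1}(f_1(p_n\delta_{t_n}q)-f_1(p_n))$ converges locally uniformly to the first-layer component of the blow-down, pulled back to $\tilde N$.

### Three lemmas

The first is a form of the Mautner phenomenon.

**Lemma 1.** *If $u$ is uniformly continuous on $\tilde N$, then the identity component $S$ of $\Sigma=\{g:u(pg)=u(p)\text{ for all }p\}$ is normal.*

*Proof.* The function $\tau(g)=\sup_p|u(pg)-u(p)|$ is continuous, is bi-invariant under $\Sigma$, and vanishes exactly on $\Sigma$. Identify $\tilde N/S$ with a Euclidean space by Malcev coordinates. Since $\Sigma/S$ is discrete, $\tau$ has a positive minimum on a small sphere about the origin.

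If $S$ is not normal, choose $g_n\to1$ outside its normalizer. The $S$-orbit of $g_nS$ is the image of a nonconstant polynomial map, so it is connected and unbounded. For large $n$ it therefore meets the sphere. But $\tau$ equals $\tau(g_n)\to0$ on this orbit, a contradiction. ∎

Next consider a finite system $P\chi$ of homogeneous left-invariant differential expressions in the components of a function $\chi$. The components may be assigned different degrees. Replacing the generators by complex numbers $\xi$ gives the symbol $P(\xi)$. Say that $P$ has *finite type* if $P(\xi)$ is injective for all $\xi\neq0$. The next lemma is a version of Tanaka's finiteness criterion [Ta].

**Lemma 2.** *If $P$ has finite type and $D$ is a sufficiently long word, then each component of $D\chi$ can be written as $\sum D_\alpha(P\chi)_\alpha$. Here $D_\alpha\in U$ is independent of $\chi$, and the identity is homogeneous. In particular, distributional solutions of $P\chi=0$ are polynomials.*

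*Proof.* Let $\mathcal M$ be the graded $U$-module presented by $P$. We must show that it is finite-dimensional. By the Nullstellensatz, $\mathcal M/(\gamma_2\tilde{\mathfrak n})\mathcal M$ is finite-dimensional.

Suppose $\mathcal M$ is not. Since $U$ is Noetherian, we may pass to an infinite-dimensional quotient in which all nonzero graded submodules have finite codimension. Choose an iterated bracket $Z=[Z',Z'']$ of generators, of maximal length among those acting nontrivially. Its action commutes with $U$, so $Z\mathcal M$ has finite codimension. By the graded Nakayama lemma, $\mathcal M$ is finitely generated over $\mathbb R[Z]$, necessarily of rank $r>0$. Taking the trace of $[Z',Z'']$ over $\mathbb R(Z)$ gives $rZ=0$, a contradiction. ∎

Finally, let $\chi$ be a smooth function on $\tilde N$ with values in a finite-dimensional space that carries a norm $\|\cdot\|_p$ for each $p\in\tilde N$. Write $\chi\prec\ell^a$ if

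$$\Big\|\int\chi(p\,\delta_\ell q)\,\psi(q)\,dq\Big\|_p\le C_\psi\,\ell^a\qquad(p\in\tilde N,\ \ell\ge1,\ \psi\in C_c^\infty), \tag{3}$$

with $C_\psi$ bounded on bounded sets of test functions. Integration by parts then gives $D\chi\prec\ell^{a-\deg D}$.

A test function of integral zero is a divergence. Expanding brackets, it is a sum $\sum Z\psi_Z$ over the generators, with $\psi_Z\in C_c^\infty$. Consequently:

- **(F3)** If $Z\chi\prec\ell^{a-\deg Z}$ for every generator $Z$, then (3) holds for test functions of integral zero.

**Lemma 3.** *Let $0<\varepsilon<1$. Suppose $\|\chi(p\delta_\ell q)\|_p=O(\ell^\varepsilon)$, uniformly in $p$, in $\ell\geq1$ and for $q$ in compact sets. Suppose also that*

$$D\chi\prec\ell^{\varepsilon-1-\deg D} \tag{4}$$

*for all sufficiently long words $D$. Then there is a constant vector $\chi_\infty$ with $\chi-\chi_\infty\prec\ell^{\varepsilon-1}$. In particular, $\sup_p\|\chi_\infty\|_p<\infty$.*

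*Proof.* Suppose (4) holds for $ZD$, for every generator $Z$. Put $a=\varepsilon-1-\deg D<0$ and $A(\ell)=\int (D\chi)(p\delta_\ell q)\psi(q)\,dq$. Then $\ell A'(\ell)$ is an integral of the same kind against a test function of integral zero. By (F3), $A(\ell)$ converges with error $O(\ell^a)$. The limit vanishes if $\int\psi=0$, so it is a fixed vector times $\int\psi$.

If $D$ is nonempty, the limit is zero, because $D\chi\prec\ell^{\varepsilon-\deg D}$. Downward induction thus proves (4) for all nonempty words. The empty word then gives $\chi_\infty$ and the required estimate.

Changing $p$ translates $\psi$ by $O(1/\ell)$, and so changes the integral by $O(\ell^{\varepsilon-1})$. Hence $\chi_\infty$ does not depend on $p$. For the last assertion, take $\ell=1$. ∎

## 3. Averaging the Maurer–Cartan equation

Call a function *tame* if it is $O((1+|p|)^\varepsilon)$ for every $\varepsilon>0$.

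**Lemma 4.** *Let $\mathfrak a$ be an abelian ideal of a Lie algebra $\mathfrak g$, and let $\omega$ be a tame $\mathfrak g$-valued solution of (2) on $N$. If $\omega$ modulo $\mathfrak a$ is a constant homomorphism, then that homomorphism lifts to a homomorphism $\mathfrak n\to\mathfrak g$.*

*Proof.* Since $\mathfrak a$ is abelian, $R$ is an affine map on the affine space of linear lifts. Its image is therefore closed. Let $\phi_\ell=\int\omega(\delta_\ell q)\psi(q)\,dq$, where $\int\psi=1$. Averaging (2) and integrating by parts gives $R(\phi_\ell)=O(\ell^{\varepsilon-1})$. So $0$ lies in the image. ∎

To pass from abelian ideals to ideals of class two, we use the classical vanishing of reduced cohomology. Shalom [Sh] introduced this tool into the subject. We include the version we need.

**Lemma 5.** *Let $\mathcal H$ be a unitary representation of $N$ without invariant vectors, and let $V$ be a finite-dimensional nilpotent $\mathfrak n$-module. Every $1$-cocycle $\alpha:\mathfrak n\to\mathcal H^\infty\otimes V$ is a norm limit of coboundaries $dv$, with $v\in\mathcal H^\infty\otimes V$.*

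*Proof.* Choose a complete flag of ideals $\mathfrak n_i=\mathfrak n_{i-1}+\mathbb RZ_i$. Then $\mathcal H$ is the sum of the invariant subspaces $\mathcal H^{N_{i-1}}\ominus\mathcal H^{N_i}$. On the $i$-th one, $Z=Z_i$ commutes with $N$ and has no kernel. By taking spectral projections, we may assume that it has a bounded inverse.

The Lie derivative $\mathcal L_Z=d\iota_Z+\iota_Zd$ on cochains is this operator plus a commuting nilpotent operator. It is therefore invertible, and $\alpha=d(\mathcal L_Z^{-1}\iota_Z\alpha)$. ∎

**Proposition 6.** *Let $\mathfrak k\supset\gamma_2$ be an ideal of class at most two, and let $f:N\to H$ be a quasi-isometry. If the induced map $N\to\mathfrak h/\mathfrak k$ is at bounded distance from a homomorphism $c$, then $N\cong H$.*

*Proof.* Write the induced map as $c+u$. Replace $f$ by $f\exp(-\sigma u)$, where $\sigma:\mathfrak h/\mathfrak k\to\mathfrak h$ is a linear section. Now $\omega\equiv c$ modulo $\mathfrak k$, and each derivative of $\omega$ is still bounded.

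The closure $\Omega$ of the left translates of $\omega$ in $C^\infty_{\rm loc}$ is compact. Its points are the forms of quasi-isometries with uniform constants. By amenability, $\Omega$ carries an ergodic $N$-invariant probability measure, with expectation $\mathbb E$. Evaluation at the identity makes $\omega$ a solution of (2) whose coefficients are smooth vectors in $L^2(\Omega)$.

Put $\phi=\mathbb E\omega$ and $\alpha=\omega-\phi$. The form $\alpha$ takes values in $\mathfrak k$. Let $\mathfrak z=[\mathfrak k,\mathfrak k]$. Since $\mathfrak k$ acts trivially on $\mathfrak k/\mathfrak z$ and on $\mathfrak z$, both are nilpotent $\mathfrak n$-modules through $c$. Equation (2) reads

$$R(\phi)+d_\phi\alpha+\tfrac12[\alpha\wedge\alpha]=0,\qquad d_\phi\alpha=d\alpha+[\phi\wedge\alpha].$$

Taking expectations gives $R(\phi)=-\frac12\mathbb E[\alpha\wedge\alpha]$, which has values in $\mathfrak z$. Hence $\bar\alpha=\alpha\bmod\mathfrak z$ is a cocycle of mean zero. By Lemma 5, $\bar\alpha=\lim d_\phi v_n$.

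The bracket induces an equivariant pairing $\mathfrak k/\mathfrak z\times\mathfrak k/\mathfrak z\to\mathfrak z$, so

$$\mathbb E[\alpha\wedge\alpha]=\lim\mathbb E[d_\phi v_n\wedge\bar\alpha]=\lim d_\phi\,\mathbb E[v_n,\bar\alpha].$$

The coboundaries form a closed subspace of the finite-dimensional space $C^2(\mathfrak n;\mathfrak z)$. Thus $R(\phi)=-d_\phi\zeta$ for some linear $\zeta:\mathfrak n\to\mathfrak z$. Since $\mathfrak z$ is abelian, $\phi+\zeta$ is a homomorphism.

Suppose it is not onto. Then a nonzero character $\xi$ of $\mathfrak h$ kills its image, and so also that of $\phi$. The cocycle $\xi\omega$ has mean zero and is a limit of coboundaries $dv$. For a point of $\Omega$, let $f'$ be the corresponding map with $f'(1)=1$. Integration along a geodesic gives, for $q$ in the ball $B(r)\subset N$,

$$\|\xi f'(q)\|_{L^2(\Omega)}\le2\|v\|+Cr\|\xi\omega-dv\|.$$

So the left side is $o(r)$, uniformly on $B(r)$. On the other hand, each $f'$ is a quasi-isometry with uniform constants. For large $r$, we therefore have $|\xi f'|\ge r/C$ on some ball of radius $r/C$ inside $B(r)$. Such a ball occupies a definite fraction of $B(r)$, which contradicts Fubini's theorem.

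Hence $\phi+\zeta$ is onto. By Pansu's theorem $\dim N=\dim H$, so it is an isomorphism. ∎

## 4. Proof of Theorem B

Let $f:N\to H$ be a smooth quasi-isometry as in §2. Write $\pi f=(\Phi,F)$, where $F$ has values in $E$ and $\Phi=(\Phi_0,\Phi_1,\Phi_2)$ has values in $M$. Boundedness of the Maurer–Cartan form says

$$dF=O(1),\qquad d\Phi=e^{F}\alpha,\qquad\alpha=O(1). \tag{5}$$

By Proposition 6 and (B3), it suffices to prove the following.

**Proposition 7.** *Under (B1) and (B2), $F$ is at bounded distance from a homomorphism.*

Dividing $M$ by $\{m\in M_0:Em=0\}$, we may assume that this subspace is zero. Conditions (B1) and (B2) give

$$W:=\mathfrak k/\gamma_2=\{w\in V_1:[w,V_2]=0\}.$$

The last expression also defines a subspace $W_N$ of the first layer of $\operatorname{gr}\mathfrak n$, and every graded isomorphism carries $W_N$ onto $W$. Choose generators $X_i,Y_j$ so that the $Y_j$ project to a basis of $W_N$. Let $\mathcal X,\mathcal Y$ be their spans. In this section $X$ denotes one of the $X_i$, and $Y,Y'$ denote elements of $\mathcal Y$.

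In every blow-down, the $E$-component has zero derivative along $\mathcal Y$ almost everywhere, so it is constant on $Y$-lines. Hence

$$\eta(t):=\sup\{|F(p\exp aY_j)-F(p)|:\ p\in\tilde N,\ j,\ |a|\le t\}=o(t).$$

Moreover, a blow-down maps every $Y$-line to a bi-Lipschitz horizontal curve. This gives:

- **(F4)** If $t_n\to\infty$, every limit of the curves $a\mapsto t_n^{-1}\big(f_1(p_n\exp t_naY)-f_1(p_n)\big)$ has, almost everywhere, derivative in $W$ of norm at least $|Y|/C$.

### Step 1. Anisotropic limits are homomorphisms

Let $\delta_{\ell,t}$ be the automorphism of $\tilde N$ that multiplies $\mathcal X$ by $\ell$ and $\mathcal Y$ by $t$.

**Lemma 8.** *Let $\ell_n\to\infty$ and $t_n/\ell_n\to\infty$. Suppose $\eta(at_n)\le C\ell_n(a^\sigma+a)$ for all $a>0$, with $0<\sigma<1$. For any points $p_n$, replace $f$ by $f(p_n)^{-1}f(p_n\,\cdot)$ and put*

$$F^n=\ell_n^{-1}F\circ\delta_{\ell_n,t_n},\qquad\Phi^n_i=(t_n\ell_n^i)^{-1}\Phi_i\circ\delta_{\ell_n,t_n}.$$

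*A subsequence of $(\Phi^n,F^n)$ converges locally uniformly to a homomorphism $\tilde N\to M\rtimes E$ of the form*

$$X\mapsto c(X),\qquad Y\mapsto b(Y)+c'(Y).$$

*Here $c:\mathcal X\to E$ and $b:\mathcal Y\to M_0$ are onto, and $c':\mathcal Y\to E$ is linear.*

*Proof.* By (F1), $|F^n(pq)-F^n(p)|\le C(|q|^\sigma+|q|)$. By (5), locally uniformly,

$$X\Phi^n=O(\ell_n/t_n),\qquad Y\Phi^n=e^{F^n}Y\Phi^n_0+O(1/\ell_n).$$

The $\Phi_0^n$ are uniformly Lipschitz, so their horizontal derivatives subconverge weak-$*$. We obtain a limit, denoted $(\Phi,F)$ in this proof, that satisfies in distributions

$$X\Phi=0,\qquad Y\Phi=e^F\,b(Y),\qquad b(Y):=Y\Phi_0\in L^\infty. \tag{6}$$

We may assume that $t_n^{-1}f_1\circ\delta_{\ell_n,t_n}$ also converges. By (F4) and Fubini's theorem, the derivative of its limit maps $\mathcal Y$ isomorphically onto $W$ at almost every point. Since $W$ projects onto $M_0$, the map $b:\mathcal Y\to M_0$ is onto almost everywhere.

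*The $X$-directions.* Let $J$ be the normal subgroup generated by $\exp\mathcal X$, with Lie algebra $\mathfrak j$. By Lemma 1, $\Phi_0$ is $J$-invariant. Since $J$ is normal, so is $b$.

As $(\operatorname{ad}X)^sY=0$, we have $X^sY\in UX$. Therefore

$$X^s\big(F\,b(Y)\big)=X^sY\Phi_1=0.$$

On almost every $X$-line, $b$ is constant and onto. By (B1), $F$ is a polynomial on that line, and hence affine because it has linear growth. By (F2) and continuity, $F$ has the same slope $c(X)$ on all $X$-lines. Extend $c$ to a homomorphism $\tilde N\to E$ that kills $\mathcal Y$. By Lemma 1, $u=F-c$ is $J$-invariant.

Let $v\in E$ be small. Since $f$ is a quasi-isometry, there are points $q_n$ with $|q_n|\le\ell_n$ and $F^n(\delta_{\ell_n,t_n}^{-1}q_n)\to v$. Since $t_n/\ell_n\to\infty$, the points $\delta_{\ell_n,t_n}^{-1}q_n$ subconverge to a point of the subgroup generated by $\exp\mathcal X$. There $F=c$. Thus $c$ is onto.

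*The $Y$-directions.* Put $\Psi=e^{-c}\Phi$. By (6), $Y\Psi=e^ub(Y)$ is $J$-invariant, and

$$YX\Psi=-c(X)\,e^u\,b(Y).$$

Commuting powers of $Y'$ to the right shows that $(Y')^{2s}YX\in U\,\mathfrak j\,U\,Y'$. This operator kills $\Psi$, because $Y'\Psi$ and all its derivatives are $J$-invariant. So $c(X)e^ub(Y)$ is polynomial along almost every $Y'$-line.

Its $M_1$-component $c(X)b(Y)$ is bounded, hence invariant under $\mathcal Y$ as well as $\mathcal X$, hence constant. Since $c$ is onto and $E$ kills no nonzero vector of $M_0$, the map $b$ is constant.

Its $M_2$-component is $u\,c(X)b(Y)$. By (B1), $u$ is polynomial along $Y'$-lines. As before, it is affine on them, with a slope $c'(Y')$ independent of the line.

The Maurer–Cartan form of $(\Phi,F)$ is thus constant on the generators, so $(\Phi,F)$ is a homomorphism. ∎

### Step 2. Subpolynomial oscillation along $\mathcal Y$

**Lemma 9.** *For every $\varepsilon>0$, $\eta(t)=O(t^\varepsilon)$ as $t\to\infty$.*

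*Proof.* We apply Lemma 8 twice with $\ell_n=\eta(t_n)$. Each time we choose $p_n$ to realize at least half the supremum defining $\eta(t_n)$, so the limit has $c'\ne0$. The condition $t_n/\ell_n\to\infty$ holds because $\eta(t)=o(t)$.

Suppose first that $\eta(t)/t^{3/4}$ is unbounded. Choose $t_n\to\infty$ at which this ratio attains its maximum over $(0,t_n]$. Since $\eta$ is monotone and subadditive, Lemma 8 applies with $\sigma=3/4$.

Let $Z=[Y,[X,Y']]$. By the definition of $W_N$, its image in $\mathfrak n$ lies in $\gamma_4\mathfrak n$. So for some $Z'\in\gamma_4\tilde{\mathfrak n}$, the field $Z-Z'$ kills all functions pulled back from $N$. Thus $\Phi^n$ is killed by

$$Z-\ell_nt_n^2\,\delta_{\ell_n,t_n}^{-1}Z'=Z+O(t_n^2/\ell_n^3),$$

which tends to $Z$. The limit homomorphism therefore kills $Z$. That is, $c'(Y)c(X)b(Y')=0$ for all $X,Y,Y'$. By (B1), $c'=0$, a contradiction. Hence $\eta(t)=O(t^{3/4})$.

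Now suppose $\eta(t)/t^\varepsilon$ is unbounded for some $0<\varepsilon<3/4$. Let $t_n$ maximize $\eta(t)/(t^\varepsilon+t^{7/8}/n)$. The maxima tend to infinity, so $t_n,\ell_n\to\infty$. Also

$$\eta(at_n)\le\ell_n\max(a^\varepsilon,a^{7/8}).$$

Lemma 8 applies, and the limit of $F^n$ grows sublinearly along the $Y_j$-lines. Again $c'=0$, a contradiction. ∎

### Step 3. Subpolynomial distance from a homomorphism

For the rest of this section, $\deg X_i=1$ and $\deg Y_j=3$, so $\delta_\ell=\delta_{\ell,\ell^3}$. By Lemma 9, Lemma 8 applies with $t_n=\ell_n^3$ and arbitrary base points. The next proof compares parallel cosets of a normal subgroup, an idea of Farb and Mosher [FM2].

**Lemma 10.** *There is a surjective homomorphism $c:N\to E$ that kills $\mathcal Y$ and for which $u=F-c$ satisfies, for every $\varepsilon>0$,*

$$|u(pq)-u(p)|\le C_\varepsilon(1+|q|)^\varepsilon\qquad(p,q\in\tilde N).$$

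*Proof.* Let $I$ be the normal subgroup generated by $\exp\mathcal Y$. If $k\in I$ and $|k|\le r$ with $r\geq1$, then $\delta_{1,r^s}^{-1}k$ lies in a fixed compact set. By (F1) and Lemma 9,

$$|F(pk)-F(p)|\le C_\varepsilon(1+|k|)^\varepsilon\qquad(k\in I). \tag{7}$$

Fix a base point and translate it and its image to $1$. All constants below are independent of this point. Fix a smooth compactly supported probability density $\kappa$ on $I$. For large $\ell$ and $Z\in\operatorname{Lie}I$, put

$$\langle\chi\rangle=\int_I\chi(\delta_\ell k)\kappa(k)\,dk,\qquad L_i(Z)=\langle Z\Phi_i\rangle.$$

By Lemma 8 and integration by parts, $L_0|_{\mathcal Y}$ subconverges to a surjection along any sequence of base points and scales $\ell\to\infty$. So (B1) gives, for all large $\ell$,

$$|v|\le C\max_j|v\,L_0(Y_j)|\qquad(v\in E). \tag{8}$$

Let $x_a=\exp(aX)$ and $Y_a=\operatorname{Ad}(x_a)Y$, with $|a|\le\ell$. For $k\in\delta_\ell(\operatorname{supp}\kappa)$, (7) gives

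$$F(kx_a)=F(x_a)+O(\ell^\varepsilon)=O(\ell).$$

By (5), $\Phi_i(kx_a)-\Phi_i(k)=O(\ell^{i+1})$. Differentiate this difference in $k$ along $Y_a$, average, and integrate by parts. Since $\delta_\ell^{-1}Y_a=\ell^{-3}Y_{a/\ell}$, we get

$$\big\langle(Y\Phi_i)(\,\cdot\,x_a)\big\rangle=L_i(Y_a)+O(\ell^{i-2}).$$

Now $Y\Phi_1=F\,Y\Phi_0+O(1)$ by (5). Therefore

$$F(x_a)\,L_0(Y_a)=L_1(Y_a)+O(\ell^\varepsilon).$$

For $i=0,1$, the function $a\mapsto L_i(Y_a)$ is a polynomial of degree less than $s$ and is $O(\ell^i)$ on $[-\ell,\ell]$. Its coefficient of $a^m$ is thus $O(\ell^{i-m})$. For $|a|\le\sqrt\ell$ we have $F(x_a)=O(\sqrt\ell)$, and it follows that $F(x_a)L_0(Y)$ is affine in $a$ up to $O(\ell^\varepsilon)$. By (8), so is $F(x_a)$.

Thus on every $X$-segment of length $T\ge1$, the function $F$ is within $O(T^{2\varepsilon})$ of an affine function. The slopes at scales $T$ and $2T$ differ by $O(T^{2\varepsilon-1})$, so they converge. By (F2), the limit $c(X)$ does not depend on the line. Summing the differences gives

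$$F(p\exp aX)-F(p)=a\,c(X)+O((1+|a|)^{2\varepsilon}).$$

Set $c(\mathcal Y)=0$. Lemma 9 and (F1) now give the estimate for $u$. Finally, $c$ is onto because $f$ is a quasi-isometry and $u$ is sublinear. ∎

### Step 4. Bounded distance

*Proof of Proposition 7.* Take $c,u$ from Lemma 10. Put $\Psi=e^{-c}\Phi$ and $\beta=e^u\alpha$. On $M$ use the norms

$$\|m\|_p=|e^{-u(p)}m|.$$

Multiplication by $c(X)$ is bounded in these norms, uniformly in $p$. By Lemma 10, $\|\beta(p\delta_\ell q)\|_p=O(\ell^\varepsilon)$ for $q$ in compact sets.

Equation (5) gives $Y\Psi=\beta(Y)$ and $X\Psi=\beta(X)-c(X)\Psi$. Since $c(X)^3=0$ on $M$,

$$X^3\Psi=\big(X^2-c(X)X+c(X)^2\big)\beta(X).$$

Thus $Y_j\Psi\prec\ell^\varepsilon$ and $X_i^3\Psi\prec\ell^\varepsilon$. The system $(Y_j\Psi,X_i^3\Psi)$ has finite type and is homogeneous of degree three. By Lemma 2, $D\Psi\prec\ell^{\varepsilon+3-\deg D}$ for long words $D$.

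Consider

$$\chi=c(X)\beta(Y)=Y\beta(X)-YX\Psi.$$

Since $\deg YX=4$, we have $D\chi\prec\ell^{\varepsilon-1-\deg D}$ for long words. Lemma 3 gives a vector $\chi_\infty=(0,m_1,m_2)$ such that $e^{-u(p)}\chi_\infty$ is bounded in $p$. Its $M_2$-component is $m_2-u(p)m_1$, so $u(p)m_1$ is bounded.

The vector $m_1$ is the limit of the averages of $c(X)\,Y\Phi_0$. By Lemma 8, it equals $c(X)b(Y)$ for a surjection $b:\mathcal Y\to M_0$. Hence $u(p)\,c(X)\,b(Y)$ is bounded for all $X,Y$. By (B1), $u$ is bounded. ∎

This proves Theorem B.

## 5. Proof of Theorem A

We use de Graaf's classification and notation [dG]; see also the tables in [Co]. By Pansu's theorem, we need only separate algebras with the same graded algebra. In dimension at most six, the classes with more than one member are the following rows.

| Graded algebra | Other members |
|---|---|
| $L_{5,3}^*$ | $L_{5,5}$ |
| $L_{5,7}^*$ | $L_{5,6}^*$ |
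| $L_{6,3}^*$ | $L_{6,5},\ L_{6,10}$ |
| $L_{6,7}^*$ | $L_{6,6}^*,\ L_{6,11}^*,\ L_{6,12}^*,\ L_{6,13}$ |
| $L_{6,9}$ | $L_{6,24}(0),\ L_{6,24}(1),\ L_{6,24}(-1)$ |
| $L_{6,16}^*$ | $L_{6,14}$ |
| $L_{6,18}^*$ | $L_{6,15}^*,\ L_{6,17}^*$ |
| $L_{6,25}^*$ | $L_{6,23}$ |

The starred algebras have the following brackets, where $ij{\to}k$ means $[e_i,e_j]=e_k$.

- $L_{5,3},L_{6,3}$: $12{\to}3,\ 13{\to}4$.
- $L_{5,7},L_{6,7}$: $12{\to}3,\ 13{\to}4,\ 14{\to}5$. For $L_{5,6},L_{6,6}$ add $23{\to}5$. For $L_{6,16}$ add instead $25{\to}6,\ 43{\to}6$.
- $L_{6,12}$: $12{\to}3,\ 13{\to}4,\ 14{\to}6,\ 25{\to}6$. For $L_{6,11}$ add $23{\to}6$.
- $L_{6,18}$: $12{\to}3,\ 13{\to}4,\ 14{\to}5,\ 15{\to}6$. For $L_{6,17}$ add $23{\to}6$. For $L_{6,15}$ add instead $23{\to}5,\ 24{\to}6$.
- $L_{6,25}$: $12{\to}3,\ 13{\to}5,\ 14{\to}6$.

In each case $\mathfrak k=\langle e_2,e_3,\dots\rangle$ satisfies (1), so the group is rigid by Theorem B.

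Only two rows contain more than one unstarred algebra. These algebras are rational, so by Sauer's theorem [Sa] it suffices to separate their cohomology rings. We use the cubic form $H^2\to H^6\cong\mathbb R$ given by $\alpha\mapsto\alpha^3$. Write $\theta^{ij}=\theta^i\wedge\theta^j$. Unlisted differentials are zero.

**The row of $L_{6,3}$.** For $L_{6,5}$ we have $d\theta^3=\theta^{12}$ and $d\theta^5=\theta^{13}+\theta^{24}$. The form $\theta^{15}+\theta^{34}+\theta^{26}$ is closed and has nonzero cube.

For $L_{6,10}$ we have $d\theta^3=\theta^{12}$ and $d\theta^6=\theta^{13}+\theta^{45}$. Suppose $\theta^6\wedge\mu+\nu$ is closed, where $\mu,\nu$ do not involve $\theta^6$. Then $\mu\in\langle\theta^1,\theta^2,\theta^4,\theta^5\rangle$ and $(\theta^{13}+\theta^{45})\wedge\mu\in\langle\theta^{124},\theta^{125}\rangle$. This forces $\mu=0$, so the cubic form vanishes.

**The row of $L_{6,9}$.** These algebras have

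$$d\theta^3=\theta^{12},\qquad d\theta^5=\theta^{13}+a\theta^{24},\qquad d\theta^6=\theta^{23}+b\theta^{14},$$

with $(a,b)=(0,0)$ for $L_{6,9}$ and $a=1$ for $L_{6,24}(b)$. The closed $2$-forms are

$$x(\theta^{15}+a\theta^{34})+y(\theta^{16}+\theta^{25})+z(\theta^{26}-b\theta^{34})$$

plus combinations of $\theta^{12},\theta^{13},\theta^{14},\theta^{23},\theta^{24}$. The cubic form is a nonzero constant times

$$(xz-y^2)(ax-bz).$$

It vanishes identically for $L_{6,9}$. For $L_{6,24}(b)$ it defines a smooth conic and a line. These meet in two, one or no real points according as $b=1,0,-1$. The four rings are therefore pairwise nonisomorphic. ∎

## 6. Proofs of Theorem C and Corollary D

In this section all generators have degree one. Let $f:N\to H$ be a smooth quasi-isometry, and identify $\operatorname{gr}\mathfrak n$ with $\operatorname{gr}\mathfrak h$. Let $(x,x_2):N\to V_1\oplus V_2$ be the quotient map in exponential coordinates, chosen to send the generators into $V_1$. Let $(F,F_2)$ be the exponential coordinates of $f$ modulo $\gamma_3$. For each generator $X$,

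$$Xx_2=\tfrac12[x,X],\qquad XF_2=\tfrac12[F,XF]+O(1). \tag{9}$$

### The first layer

**Lemma 11.** *Under (C1), $F-\lambda x$ is tame for some real $\lambda\ne0$.*

*Proof.* Consider the condition that the horizontal derivative of $u:\tilde N\to V_1$ be scalar. This system has finite type, since a rank-one matrix of size at least two is not scalar. By Lemma 2, its solutions are polynomials. So its solutions of growth $O((1+|q|)^{3/2})$ have the form $\lambda x+v$.

By (C1), this applies to the first-layer component of every blow-down, and there $\lambda\ne0$. Consequently

$$\Delta(\ell):=\sup_p\ \inf_{\lambda\in\mathbb R,\,v\in V_1}\ \sup_{|q|\le\ell}|F(pq)-\lambda x(q)-v|=o(\ell).$$

It suffices to show that $\Delta(\ell)=O(\ell^\varepsilon)$ for every $0<\varepsilon<1$. The best slopes on the balls $\{|q|\le2^m\}$ then converge at rate $2^{m(\varepsilon-1)}$, which gives the lemma.

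Suppose this bound fails. Choose $\ell_n$ at which $\Delta(\ell)/(\ell^\varepsilon+\ell^{3/2}/n)$ is at least half its supremum. Put $\Delta_n=\Delta(\ell_n)$. Then $\ell_n,\Delta_n\to\infty$, and

$$\Delta(a\ell_n)\le2\max(a^\varepsilon,a^{3/2})\,\Delta_n. \tag{10}$$

Choose $p_n$ at which the infimum defining $\Delta_n$ is at least $\Delta_n/2$, and let $\lambda_n$ be a best slope there. After passing to a subsequence, $\lambda_n\to\lambda\ne0$. Translate $p_n$ and its image to $1$, and put

$$u=F-\lambda_nx,\qquad w=F_2-\lambda_n^2x_2-\tfrac12\lambda_n[x,u].$$

By (9),

$$Xw=\lambda_n[u,X]+\tfrac12[u,Xu]+O(1). \tag{11}$$

Set $u^n=\Delta_n^{-1}u\circ\delta_{\ell_n}$ and $w^n=(\Delta_n\ell_n)^{-1}w\circ\delta_{\ell_n}$. By (10), the best slopes of $u^n$ on nested balls of radii $a$ and $2a$ differ by $O(\max(a^{\varepsilon-1},a^{1/2}))$. Summing over dyadic scales shows that the $u^n$ are locally uniformly Hölder and are $O((1+|q|)^{3/2})$. A subsequential limit $u^\infty$ is not of the form $\mu x+v$, by the choice of $p_n$.

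The functions $(Xu)\circ\delta_{\ell_n}=(\Delta_n/\ell_n)Xu^n$ are uniformly bounded and tend to zero in distributions, hence weak-$*$. By (11), the $w^n$ subconverge locally uniformly, and $Xw^\infty=\lambda[u^\infty,X]$. Therefore

$$[X,Y]w^\infty=\lambda\big([Xu^\infty,Y]+[X,Yu^\infty]\big).$$

Suppose $\sum[X_i,Y_i]=0$ in $V_2$, with $X_i,Y_i$ in the span of the generators. In $\tilde{\mathfrak n}$, this sum differs from an element of $\ker(\tilde{\mathfrak n}\to\mathfrak n)$ by an element of $\gamma_3\tilde{\mathfrak n}$. The latter disappears under rescaling, so the sum kills $w^\infty$.

Thus the horizontal derivative of $u^\infty$, paired with any test function, extends to a graded derivation of $V_1\oplus V_2$. By (C1), it is scalar. The first paragraph gives $u^\infty=\mu x+v$, a contradiction. ∎

### Induction on the layers

*Proof of Theorem C.* For $j\ge2$, consider the statement:

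$(*_j)$ There is a smooth map $g:N\to H$ with tame Maurer–Cartan form, whose reduction modulo $\gamma_j$ is a homomorphism inducing $\lambda\cdot\mathrm{id}$ on $V_1$.

Right multiplication by $\exp u$ preserves tameness of the form whenever $u$ and $du$ are tame, because the new form is polynomial in $u$, $du$ and the old form. So Lemma 11 gives $(*_2)$: multiply $f$ by the exponential of a linear lift of $\lambda x-F$.

Assume $(*_j)$. If $\gamma_j$ is abelian, Lemma 4 gives a homomorphism $\mathfrak n\to\mathfrak h$ that is onto modulo $\gamma_2$. It is therefore onto, and so an isomorphism.

Otherwise, apply Lemma 4 to the abelian ideal $\gamma_j/\gamma_{j+2}$ of $\mathfrak h/\gamma_{j+2}$. Split this ideal linearly as $V_j\oplus V_{j+1}$. Modulo $\gamma_{j+2}$ we obtain

$$g=\phi\cdot\exp(v+w),$$

where $\phi$ is a homomorphism and $v,w$ take values in $V_j,V_{j+1}$. Tameness of the form of $g$ implies that $dv$ is tame and that $Xw+\lambda[X,v]$ is tame for every generator $X$.

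The system $(Xw+\lambda[X,v])_X$ is homogeneous if $v$ has degree one and $w$ degree zero. It has finite type. Indeed, if $\xi(X)w+\lambda[X,v]=0$ for all $X$, then $\operatorname{ad}v$ has rank at most one on $V_1^{\mathbb C}$. So $v=0$ by (C2), and then $w=0$ if $\xi\ne0$.

Use the norms $\|\cdot\|_p=(1+|p|)^{-\varepsilon}|\cdot|$. Lemma 2 gives $DXv\prec\ell^{\varepsilon-1-\deg D}$ for long words $D$. By Lemma 3, there is a linear map $A:V_1\to V_j$ such that $u=v-Ax$ satisfies $Xu\prec\ell^{\varepsilon-1}$. Being a limit of averages, $A$ does not depend on $\varepsilon$.

Let $m(p,\ell)=\int u(p\delta_\ell q)\psi(q)\,dq$, with $\int\psi=1$. Then $u(p)-m(p,1)$ is tame. By (F3),

$$|m(p,2\ell)-m(p,\ell)|\le C(1+|p|)^\varepsilon\ell^\varepsilon,$$

and $|m(p,\ell)-m(1,\ell)|\le C\ell^\varepsilon$ when $\ell\ge1+|p|$. Summing over dyadic scales shows that $u$ is tame.

Lift $u$ linearly to $\gamma_j$ and replace $g$ by $g\exp(-u)$. Modulo $\gamma_{j+1}$ this map is $\phi\exp(Ax)$, which is a homomorphism because $V_j$ is central there. This proves $(*_{j+1})$. Since $\gamma_j$ is eventually abelian, the theorem follows. ∎

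### Generic presentations

*Proof of Corollary D.* Pansu [P2, Proposition 13.1] proved the following. For even $d\ge10$ and $3\le k<2d-4$, a generic two-step graded algebra with layers of dimensions $d$ and $k$ has only scalar graded automorphisms. Equivalently, the stabilizer in $GL_d(\mathbb R)$ of a generic $k$-plane in $\Lambda^2\mathbb R^d$ consists of scalars. Applied to the span of the quadratic parts of the $r_i$, this gives (C1).

For (C2), let $a_n(r)$ be the dimension of $\mathbb R\langle x_1,\dots,x_d\rangle$ modulo the $r_i$ and all words of length greater than $n$. This number is upper semicontinuous in $r$ for the Zariski topology. The Golod–Shafarevich inequality in Vinberg's form [Vi] gives, coefficientwise,

$$\sum_n a_n(r)t^n\ \ge\ \frac1{(1-t)(1-dt+kt^2)}.$$

Equality holds for $r_i^0=[x_{2i-1},x_{2i}]$, where the algebra is a free product of polynomial rings. So $a_0,\dots,a_s$ are constant on a Zariski neighbourhood of $r^0$. By the Poincaré–Birkhoff–Witt theorem, so are the dimensions of the $V_j$. On this neighbourhood, the rank condition of (C2) is Zariski open for each $2\le j<s$. It remains to check it at $r^0$.

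Work over $\mathbb C$. The generators $x_{d-1},x_d$ do not occur in $r^0$. If $v\in V_j$ and $\operatorname{ad}v$ has rank at most one on $V_1$, then $v$ commutes with a nonzero combination $y$ of these two generators. Since $j<s$, this also holds in the graded Lie algebra presented by $r^0$ with no bound on the class.

The enveloping algebra of that Lie algebra is a free product $B*\mathbb C[y]$. By the normal form for free products, the centralizer of $y$ is $\mathbb C[y]$. This contains no nonzero Lie element of degree at least two, so $v=0$. Theorem C now applies. ∎
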